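\documentclass[12pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{natbib}

\theoremstyle{definition}
\newtheorem{example}{Example}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\init}{\operatorname{in}}

\begin{document}

\title{Unisolvence and the cost of polynomial interpolation in several variables}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the number of arithmetic operations needed to interpolate a polynomial at $N$ arbitrary real or complex nodes. In one variable, this number is quasi-linear in $N$. We prove that, in any fixed number $d\geq 2$ of variables, it is at least of order $N^{\omega/2}$, where $\omega$ is the exponent of matrix multiplication. With the recently announced value $\omega=9/4$, the bound is $N^{9/8}$, and so no quasi-linear algebraic algorithm for multivariate interpolation exists. The bound applies to computing a single coefficient of the interpolant, to finding a hypersurface through given points, and to deciding whether the interpolant is unique. We also give a lower bound for every convex support in the plane, and describe a family of nodes for which the exponent $\omega/2$ is exact.
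\end{abstract}

\begin{quote}
\noindent{\bf Keywords:} algebraic complexity, border rank, matrix multiplication, multivariate interpolation, Vandermonde determinants
\end{quote}

\section{Introduction}\label{intro}

An interpolation problem consists of an $N$-dimensional space of polynomials, $N$ nodes, and $N$ values to be taken at these nodes. The nodes are called \emph{unisolvent} if exactly one polynomial in the space takes the prescribed values. In one variable, the interpolant can be found with $O(N\log^2N)$ arithmetic operations \citep{BM}, and the number of multiplications and divisions has to be of order at least $N\log N$ \citep{StrassenDegree}. In several variables, quasi-linear algorithms are available for suitable subsets of a grid \citep{HS}.

Whether arbitrary nodes can be handled equally fast is a long-standing question in computer algebra. There has been much progress on the converse task of evaluating a polynomial at many points \citep[cf.][]{NZ,KU}. For interpolation at generic nodes, quasi-linear algorithms are known only if a precomputation depending on the nodes is not charged \citep{NRS,HL}. Without precomputation, structured linear algebra solves the bivariate problem with $N^{(\omega+1)/2+o(1)}$ operations \citep{BJS}, where $\omega$ is the exponent of matrix multiplication. To our knowledge, no lower bound beyond the order $N\log N$ was known. An interpolation matrix has $N^2$ entries but only $O(N)$ parameters, so lower bounds for general matrices do not apply to it directly.

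We show that interpolation of polynomials of a given total degree, or of a given degree in each of $d\geq2$ variables, requires $\Omega(N^{\omega/2})$ multiplications and divisions. The bound $\omega\leq 9/4$ was obtained by \cite{OpenAIupper}, and the equality $\omega=9/4$ is the result of the subsequent preprint \cite{OpenAIexact}. It follows that the question above has a negative answer for algebraic algorithms over the real and the complex numbers. We have not verified the latter preprint. All our bounds are stated in terms of $\omega$ and proved independently of its value, and the negative answer needs only $\omega>2$.

In Section~\ref{secProblems}, we define three interpolation problems and their cost. We show that every algorithm for one of them computes a function with a zero or a pole along the hypersurface of nodes that are not unisolvent.

In Section~\ref{secRank}, we bound the cost of such a function from below using third derivatives. The use of truncated Taylor expansions goes back to \cite{StrassenDiv} and \cite{BS}. That all non-zero multiples of the determinant are as hard to compute as a matrix product was proved by \cite{Andrews}, building on \cite{AF}. We need a variant of this result for products of determinants, and include a proof.

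Section~\ref{secBounds} contains the new geometric step and the main results. We exhibit nodes near which a multivariate Vandermonde determinant is, to leading order, the determinant of an unstructured matrix whose size is proportional to $\sqrt N$. We derive lower bounds for the usual polynomial spaces and for all convex supports in the plane. For nodes lying on suitably many parallel lines, we determine the exponent exactly.

Section~\ref{secConclusion} summarizes the results and lists the questions that they leave open.

\section{Interpolation and unisolvence}\label{secProblems}

We begin with the problems and the model of computation. Then we describe the set of nodes that are not unisolvent, and relate it to the values computed by an algorithm.

\subsection{Interpolation problems and their cost}

Let $\K$ be $\R$ or $\C$. A \emph{support} is a finite set $\Lambda\subset\Z_{\geq0}^d$. We write $N=|\Lambda|$ and denote by $\mathcal P_\Lambda$ the span of the monomials $x^\alpha$, $\alpha\in\Lambda$. For nodes $z=(z_1,\dots,z_N)$, $z_i\in\K^d$, let
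$$M_\Lambda(z)=(z_i^\alpha)_{1\leq i\leq N,\ \alpha\in\Lambda},\qquad V_\Lambda(z)=\det M_\Lambda(z).$$
The nodes are unisolvent if and only if $V_\Lambda(z)\neq0$. The $N!$ terms in the expansion of $V_\Lambda$ are distinct monomials, so $V_\Lambda$ is a non-zero polynomial. The following problems are considered:
\begin{enumerate}
\item[(I)] Given $N$ nodes and values $y_1,\dots,y_N$, compute $\theta(f)$, where $f\in\mathcal P_\Lambda$ is the interpolant and $\theta$ is a fixed non-zero linear functional on $\mathcal P_\Lambda$.
\item[(H)] Given $N-1$ nodes, compute the coefficients of a non-zero $f\in\mathcal P_\Lambda$ that vanishes at all of them.
\item[(U)] Given $N$ nodes, decide whether they are unisolvent.
\end{enumerate}
For instance, $\theta(f)$ may be one coefficient of $f$, its value at a fixed point, or its integral over a fixed region. Thus, a lower bound for (I) also applies to computing the whole interpolant.

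An \emph{algorithm} is a finite algebraic computation tree \citep[cf.][Chapter 4]{BCS}. It may use the four arithmetic operations, constants from $\K$, tests for equality with zero, and, if $\K=\R$, sign tests. Its \emph{cost} is the largest number of non-scalar multiplications and divisions on a path. Additions, multiplications by constants, and tests are free, and the algorithm may depend on $\Lambda$ in an arbitrary way. An algorithm for (U) has to be correct on all inputs. For (I) and (H), we only require correctness outside of some algebraic hypersurface.

\begin{example}\label{exLines}
Let $R_m=\{0,\dots,m\}\times\{0,\dots,m-1\}$, so that $N=m(m+1)$, and denote the two variables by $s$ and $t$. Fix distinct numbers $\tau_0,\dots,\tau_m$, and take $m$ nodes $(s_{1j},\tau_j),\dots,(s_{mj},\tau_j)$ on each line $t=\tau_j$. The restriction of the interpolant to this line has the form
$$f(s,\tau_j)=f_j(s)+c_jQ_j(s),\qquad Q_j(s)=\prod_{i=1}^m(s-s_{ij}),$$
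where $f_j$ is the univariate interpolant of degree less than $m$, and $c_j$ is unknown. Put $w_j=\prod_{k\neq j}(\tau_j-\tau_k)^{-1}$. Numbers $\eta_0,\dots,\eta_m$ are the values at $\tau_0,\dots,\tau_m$ of a polynomial of degree less than $m$ if and only if $\sum_jw_j\eta_j=0$. Hence, the $c_j$ are determined by
$$\sum_{j=0}^m w_jc_jQ_j=-\sum_{j=0}^m w_jf_j,$$
which is a linear system of size $m+1$. Setting up this system, and recovering $f$ from its solution, takes $O(m^2\log^2m)$ operations by univariate methods. So, for these nodes, all coefficients of the interpolant can be computed with $m^{\omega+o(1)}=N^{\omega/2+o(1)}$ operations. \qed
\end{example}

\subsection{The nodes that are not unisolvent}

In one variable, the classical Vandermonde determinant splits into linear factors. The situation in several variables is different. The next lemma is a weak form of the irreducibility theorem of \cite{DT}. Irreducibility is always understood over $\C$.

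\begin{lemma}\label{lemIrr}
Assume that $\Lambda$ is not contained in a line. Then, up to a scalar, $V_\Lambda$ has exactly one irreducible factor $p_\Lambda$ that is not a variable. This factor depends on every node, is unchanged by translations of $\Lambda$, and can be chosen to be a real polynomial that takes both signs. If the monomials $x^\alpha$, $\alpha\in\Lambda$, have no common factor, then $V_\Lambda$ is a scalar multiple of a power of $p_\Lambda$.
\end{lemma}

\begin{proof}
Let $\mathbb T=(\C\setminus\{0\})^d$ and $Z=\{z\in\mathbb T^N: V_\Lambda(z)=0\}$. The set $Z$ is not empty. Its irreducible components have dimension $Nd-1$ and correspond to the irreducible factors of $V_\Lambda$ that are not variables. Further, $Z$ is the projection of
$$Y=\{([f],z)\in\mathbb P(\mathcal P_\Lambda)\times\mathbb T^N:\ f(z_1)=\dots=f(z_N)=0\}.$$
The fiber of $Y$ over $[f]$ is the $N$-th power of the zero set of $f$ in $\mathbb T$, and has dimension at most $N(d-1)$. So a component of $Y$ of dimension at least $Nd-1$ dominates $\mathbb P(\mathcal P_\Lambda)$, and its general fiber has dimension $N(d-1)$. The map $x\mapsto[x^\alpha]_{\alpha\in\Lambda}$ on $\mathbb T$ has an image of dimension at least two. By Bertini's theorem \citep[Th\'eor\`eme 6.3]{Jouanolou}, the zero set of a general $f$ in $\mathbb T$ is therefore irreducible, and so is the general fiber of $Y$. Hence, $Y$ has at most one component of dimension at least $Nd-1$, and $Z$ is irreducible.

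Permutations of the nodes and complex conjugation preserve $V_\Lambda$ up to sign, and thus preserve $p_\Lambda$ up to a scalar. So $p_\Lambda$ depends on every node and can be taken real. A translation of $\Lambda$ multiplies $V_\Lambda$ by a Laurent monomial. If the $x^\alpha$ have no common factor, then no variable divides all terms of $V_\Lambda$, and $V_\Lambda=c\,p_\Lambda^e$. This case can always be reached by a translation. Since exchanging two nodes changes the sign of $V_\Lambda$, the polynomial $p_\Lambda$ takes both signs.
\end{proof}

Along a fixed path, an algorithm computes rational functions of its input. For an irreducible polynomial $p$ and a non-zero rational function $h$, let $\ord_ph$ be the exponent of $p$ in the factorization of $h$.

\begin{definition}
A \emph{program with $L$ steps} is a sequence of rational functions $g_1,\dots,g_L$ with $g_k=u_kv_k$ or $g_k=u_k/v_k$, where $u_k$ and $v_k$ are complex linear combinations of $1$, the inputs, and $g_1,\dots,g_{k-1}$, and no divisor is the zero function. A \emph{value} of the program is a linear combination of $1$, the inputs, and $g_1,\dots,g_L$. The program \emph{detects} $p$ if $\ord_ph\neq0$ for some non-zero value $h$.
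\end{definition}

\begin{proposition}\label{propDetect}
Let $\beta\in\Lambda$ be such that $\Lambda\setminus\{\beta\}$ is not contained in a line. If (I) or (U) has an algorithm of cost $L$, then a program with at most $L$ steps detects $p_\Lambda$. If (H) has an algorithm of cost $L$, then a program with at most $L$ steps detects $p_{\Lambda\setminus\{\beta\}}$.
\end{proposition}

\begin{proof}
An algorithm for (I) or (H) has finitely many paths, so one of them is followed by a Zariski dense set of inputs on which the answer is correct. The rational functions returned by this path solve the problem identically.

For (I), Cramer's rule gives $\theta(f)=\sum_iy_iW_i/V_\Lambda$, where $W_i$ is the determinant of $M_\Lambda$ with row $i$ replaced by $(\theta(x^\alpha))_{\alpha\in\Lambda}$. The polynomial $W_i$ is non-zero, because the minors $V_{\Lambda\setminus\{\alpha\}}$ have no monomials in common. It does not depend on $z_i$, so it is not divisible by $p_\Lambda$. Thus, $\theta(f)$ has a pole along $p_\Lambda$.

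For (H), the outputs are $c_\alpha=\pm\rho\,V_{\Lambda\setminus\{\alpha\}}(z_1,\dots,z_{N-1})$ for a non-zero rational function $\rho$. Let $p=p_{\Lambda\setminus\{\beta\}}$. If $p$ divided all these minors, it would divide $V_\Lambda$, and so be a scalar multiple of $p_\Lambda$. This is impossible, since $p$ does not depend on $z_N$. Hence, $\ord_pc_\alpha\neq\ord_pc_\beta$ for some $\alpha$, and one of these two orders is non-zero.

For (U), let $p=p_\Lambda$, and consider the finitely many non-zero rational functions computed in the tree. Choose $z^*\in\K^{Nd}$ with $p(z^*)=0$, at which no other irreducible factor of their numerators and denominators vanishes. For $\K=\R$, such a point exists because an irreducible real polynomial that takes both signs divides every polynomial vanishing on its real zeros \citep[Theorem 4.5.1]{BCR}. Each of the functions with $\ord_ph=0$ is defined and non-zero at $z^*$. Choose unisolvent nodes $z$ so close to $z^*$ that these functions remain non-zero, and keep their signs if $\K=\R$. If the path followed by $z$ did not detect $p$, then $z^*$ would follow the same path and receive the same answer. But $z^*$ is not unisolvent.
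\end{proof}

\section{Third order rank}\label{secRank}

Next, we attach to a polynomial a number that bounds the length of the programs detecting it and does not increase in limits. We then estimate this number for products of determinants.

\subsection{Third order rank and computation}

The \emph{border rank} of a complex tensor is the least $r$ such that the tensor is a limit of sums of $r$ simple tensors. It does not increase when linear maps are applied to the factors, and the tensors of border rank at most $r$ form a Zariski closed set \citep[cf.][]{BCS}.

\begin{definition}
Let $F$ be a non-zero complex polynomial. For $F(z)\neq0$, let $T_F(z)$ be the tensor of third partial derivatives of $\log F$ at $z$. The \emph{third order rank} $\kappa(F)$ is the maximum border rank of $T_F(z)$. We denote by $\kappa^*(F)$ the minimum of $\kappa(G)$ over all non-zero polynomial multiples $G$ of $F$, where $G$ may involve additional variables.
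\end{definition}

The entries of $T_F(z)$ are rational functions, so the maximum is attained on a non-empty Zariski open set. Since $T_{F^e}=e\,T_F$, we have $\kappa(F^e)=\kappa(F)$ for $e\geq1$. Consequently,
\begin{equation}\label{eqBasic}
\kappa^*(F^e)=\kappa^*(F),\qquad \kappa^*(FH)\geq\kappa^*(F)\quad\mbox{for all } H\neq0.
\end{equation}

Let $A_\varepsilon$ be an affine change of variables whose coefficients are Laurent polynomials in $\varepsilon$, and which is invertible for $\varepsilon\neq0$. The \emph{initial form} $\init(F)$ is the coefficient of the lowest power of $\varepsilon$ that occurs in $F\circ A_\varepsilon$. It is non-zero, and $\init(FH)=\init(F)\init(H)$.

\begin{lemma}\label{lemLimit}
If $F_0\neq0$ is a limit of polynomials $c_n\,F\circ A_n$, where the $c_n$ are scalars and the $A_n$ are affine maps, then $\kappa(F_0)\leq\kappa(F)$. In particular, $\kappa^*(\init(F))\leq\kappa^*(F)$.
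\end{lemma}

\begin{proof}
Let $F_0(z)\neq0$. For large $n$, the tensor $T_{F\circ A_n}(z)$ is defined, and is obtained from $T_F(A_nz)$ by linear maps on the three factors. These tensors converge to $T_{F_0}(z)$, which proves the first claim. If $G$ is a non-zero multiple of $F$, extend $A_\varepsilon$ by the identity on the additional variables. Then $\init(G)$ is a non-zero multiple of $\init(F)$, and $\kappa(\init(G))\leq\kappa(G)$.
\end{proof}

\begin{proposition}\label{propProgram}
If a program with $L$ steps detects an irreducible polynomial $p$, then $\kappa^*(p)\leq8L+2$.
\end{proposition}

\begin{proof}
Let $h_1,\dots,h_J$ be the divisors used by the program, in their order of use, followed by a value with non-zero order along $p$. Then $J\leq L+1$. Consider an irreducible polynomial $r$ for which some $\ord_rh_j$ is non-zero, and take the first such $j$. All earlier divisors are units of the local ring at $r$, so $h_j$ belongs to this ring, and $\ord_rh_j>0$. There are finitely many such $r$, up to scalars. If the integer $B$ exceeds $\sum_j|\ord_rh_j|$ for each of them, then
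$$G=\prod_{j=1}^Jh_j^{B^{J-j}}$$
has positive order along each of them, and order zero along all other irreducible polynomials. So $G$ is a non-zero polynomial multiple of $p$.

Fix a point at which the program is defined and no $h_j$ vanishes. A product can be obtained from two squarings, as $4uv=(u+v)^2-(u-v)^2$, and a quotient needs one inversion in addition. Thus, near this point, $\log G$ is a linear combination of $1$ and functions
$$\gamma_k=\phi_k(\ell_k),\qquad k=1,\dots,S,\qquad S\leq3L+J\leq4L+1,$$
where $\phi_k$ is a square, an inverse, or a logarithm, and $\ell_k$ is a linear combination of $1$, the inputs, and $\gamma_1,\dots,\gamma_{k-1}$. Indicate the homogeneous parts of the Taylor expansions by superscripts, and put $\lambda_k=\ell_k^{(1)}$. For some constants $a_k,b_k,c_k$,
$$\gamma_k^{(2)}=a_k\ell_k^{(2)}+b_k\lambda_k^2,\qquad
\gamma_k^{(3)}=a_k\ell_k^{(3)}+2b_k\lambda_k\ell_k^{(2)}+c_k\lambda_k^3.$$
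By induction on $k$, all quadratic and cubic parts lie in the ideal generated by $\lambda_1^2,\dots,\lambda_S^2$. Hence, the cubic part of $\log G$ equals $\sum_{k=1}^S\lambda_k^2\mu_k$ for some linear forms $\mu_k$. As
$$\lambda^2\mu=\lim_{\varepsilon\to0}\frac{(\lambda+\varepsilon\mu)^3-\lambda^3}{3\varepsilon},$$
the tensor $T_G$ has border rank at most $2S$ at the chosen point. This holds on a non-empty Zariski open set, so $\kappa(G)\leq2S\leq8L+2$.
\end{proof}

\subsection{Multiples of determinants}

Let $\langle q,q,q\rangle$ be the tensor of the trilinear form $\operatorname{tr}(ABC)$ on $q\times q$ matrices. The exponent $\omega$ is the infimum of the numbers $\tau$ for which the rank of this tensor over $\C$ is $O(q^\tau)$. We use the following case of the asymptotic sum inequality of \cite{Schonhage}: the direct sum of $g$ copies of $\langle q,q,q\rangle$ has border rank at least $gq^\omega$.

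The proof of the next statement follows the plan of \cite{AF} and \cite{Andrews}: a multiple of a determinant is degenerated to a product of principal minors, and a matrix product is read off from these minors.

\begin{proposition}\label{propDet}
Let $X_1,\dots,X_g$ be $m\times m$ matrices whose $gm^2$ entries are linearly independent linear forms, and let $m\geq3$. Then
$$\kappa^*(\det X_1\cdots\det X_g)\geq g\lfloor m/3\rfloor^\omega.$$
\end{proposition}

\begin{proof}
Let $G$ be a non-zero multiple of the product. After a linear change of coordinates, the entries of the $X_r$ are among the variables. Give all other variables constant values for which $G$ remains non-zero. By Lemma~\ref{lemLimit}, this does not increase $\kappa(G)$.

Consider the substitutions $X_r\mapsto L_rX_rU_r$ with invertible $L_r$ and $U_r$, and take the closure of the orbit of $[G]$ in the projective space of polynomials of degree at most $\deg G$. This is a projective variety, and all its points are multiples of $\prod_r\det X_r$. The substitutions with lower triangular $L_r$ and upper triangular $U_r$ form a connected solvable group. By Borel's fixed point theorem \citep[Theorem 10.4]{Borel}, this group fixes a point $[G_0]$ of the variety. The Zariski and Euclidean closures of an orbit coincide, so $\kappa(G_0)\leq\kappa(G)$ by Lemma~\ref{lemLimit}.

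A triangular substitution multiplies $G_0$ by a character, that is, by a Laurent monomial in the diagonal entries of the $L_r$ and $U_r$. Let $\Delta_i$ denote the leading principal minor of order $i$. A general matrix $X$ equals $LU$, where $U$ has unit diagonal and the diagonal entries of $L$ are $\Delta_i(X)/\Delta_{i-1}(X)$. Therefore,
$$G_0=c\prod_{r=1}^g\prod_{i=1}^m\Delta_i(X_r)^{e_{ri}}$$
for some $c\neq0$ and integers $e_{ri}$. The minors are distinct irreducible polynomials, so $e_{ri}\geq0$ and $e_{rm}\geq1$.

Put $q=\lfloor m/3\rfloor$, and substitute
$$X_r=I_{m-3q}\oplus\begin{pmatrix}I_q&A_r&0\\0&I_q&B_r\\C_r&0&I_q\end{pmatrix},$$
where $A_r,B_r,C_r$ are $q\times q$ matrices of new variables. Then $\Delta_i(X_r)=1$ for $i\leq m-q$. Taking a Schur complement gives $\Delta_{m-q+j}(X_r)=\Delta_j(I_q+C_rA_rB_r)$ for $j=1,\dots,q$. So the cubic part of $\log G_0$ at the origin of the new variables is
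$$\sum_{r=1}^g\sum_{l=1}^qk_{rl}\,(C_rA_rB_r)_{ll},\qquad k_{rl}=\sum_{j=l}^qe_{r,m-q+j}\geq1.$$
After rescaling the rows of the $C_r$, it becomes $\sum_r\operatorname{tr}(A_rB_rC_r)$. Restricting the three factors of its tensor of third derivatives to the $A$-, $B$-, and $C$-variables, respectively, gives the direct sum of $g$ copies of $\langle q,q,q\rangle$. Thus, $\kappa(G)\geq\kappa(G_0)\geq gq^\omega$.
\end{proof}

\section{Lower bounds for interpolation}\label{secBounds}

It remains to find unstructured determinants among the initial forms of $V_\Lambda$. We do this under a combinatorial condition on the support, and then verify the condition for the supports of interest.

\subsection{Supports that contain a rectangle}

\begin{definition}
A support $\Lambda$ \emph{contains an $a\times b$ rectangle} if there are a convex set $\mathcal C\subseteq\R^d$ and an affine map $\pi=(\pi_1,\pi_2):\R^d\to\R^2$ with integer coefficients, such that $\pi$ maps $\Lambda\cap\mathcal C$ bijectively onto $\{0,\dots,a-1\}\times\{0,\dots,b-1\}$.
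\end{definition}

The next lemma treats the rectangle $R_m$ of Example~\ref{exLines}. The nodes are placed on a grid with the right number of points but with its two side lengths exchanged.

\begin{lemma}\label{lemGrid}
Assume that an affine map $\pi$ with integer coefficients maps $\Lambda$ bijectively onto $R_m$. Then there are nodes $z^0$ such that
\begin{equation}\label{eqGrid}
V_\Lambda(z^0+\varepsilon z)=c\,\varepsilon^m\det X(z)+O(\varepsilon^{m+1}),
\end{equation}
where $c\neq0$ and $X(z)$ is an $m\times m$ matrix of linearly independent linear forms.
\end{lemma}

\begin{proof}
Suppose that $M_\Lambda(z^0)$ has corank $m$, and let the columns of $E$ and the rows of $E'$ be bases of its right and left kernels. Bringing $M_\Lambda(z^0)$ to the form $I_{N-m}\oplus0$ shows that (\ref{eqGrid}) holds with $c\neq0$ and
$$X(z)=E'\left(\frac{d}{d\varepsilon}M_\Lambda(z^0+\varepsilon z)\Big|_{\varepsilon=0}\right)E.$$
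So it suffices to find $z^0$ of corank $m$ for which the linear map $z\mapsto X(z)$ is surjective.

First, let $\Lambda=R_m$. Take distinct non-zero numbers $\sigma_1,\dots,\sigma_m$, distinct non-zero numbers $\tau_0,\dots,\tau_m$, and the $m(m+1)$ nodes $(\sigma_i,\tau_j)$. Put $P(s)=\prod_i(s-\sigma_i)$. If $f\in\mathcal P_{R_m}$ vanishes at these nodes, then $f(\sigma_i,t)$ has degree less than $m$ and $m+1$ zeros, so $P$ divides $f$. Hence, the right kernel has the basis
$$P(s)\,t^l,\qquad l=0,\dots,m-1,$$
and the corank is $m$. With $w_j$ as in Example~\ref{exLines}, the relations $\sum_jw_jf(\sigma_i,\tau_j)=0$, $i=1,\dots,m$, hold for all $f\in\mathcal P_{R_m}$, and form a basis of the left kernel. When the nodes are moved to $(\sigma_i+\varepsilon\xi_{ij},\tau_j)$, one obtains
\begin{equation}\label{eqEntries}
X_{il}=P'(\sigma_i)\sum_{j=0}^mw_j\tau_j^l\,\xi_{ij}.
\end{equation}
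The numbers $P'(\sigma_i)$ and $w_j$ are non-zero, the matrix $(\tau_j^l)$ has rank $m$, and different rows of $X$ involve different variables. So every $m\times m$ matrix occurs.

In general, write $\pi(\alpha)=(\langle u,\alpha\rangle+u_0,\langle v,\alpha\rangle+v_0)$ with $u,v\in\Z^d$. For non-zero $s$ and $t$, let $\varphi(s,t)=(s^{u_1}t^{v_1},\dots,s^{u_d}t^{v_d})$. Then
$$\varphi(s,t)^\alpha=s^{-u_0}t^{-v_0}\,s^{\pi_1(\alpha)}t^{\pi_2(\alpha)}.$$
Thus, at the images of planar nodes under $\varphi$, and with a suitable order of the columns, $M_\Lambda=DM_{R_m}$ for an invertible diagonal matrix $D$. Let $z^0$ consist of the nodes $\varphi(\sigma_i,\tau_j)$. The corank and the right kernel are the same as before, and the left kernel is multiplied by $D^{-1}$. Along the curve of nodes $\varphi(\sigma_i+\varepsilon\xi_{ij},\tau_j)$, the derivative of $M_\Lambda$ is $\dot DM_{R_m}+D\dot M_{R_m}$, and the first term annihilates the right kernel. So the value of $X$ on the tangent vector of this curve is again (\ref{eqEntries}), and $X$ is surjective.
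\end{proof}

\begin{proposition}\label{propRect}
If $\Lambda$ contains a $g(m+1)\times m$ rectangle, where $g\geq1$ and $m\geq3$, then $\kappa^*(p_\Lambda)\geq g\lfloor m/3\rfloor^\omega$.
\end{proposition}

\begin{proof}
The support is not contained in a line. By Lemma~\ref{lemIrr} and (\ref{eqBasic}), we may translate it so that $\kappa^*(p_\Lambda)=\kappa^*(V_\Lambda)$.

Suppose that a support is the disjoint union of $\Lambda_1$ and $\Lambda_2$, and that $w\in\Z^d$ satisfies $\langle w,\alpha\rangle<\langle w,\alpha'\rangle$ for all $\alpha\in\Lambda_1$, $\alpha'\in\Lambda_2$. Multiply the $k$-th coordinate of each of the first $|\Lambda_1|$ nodes by $\varepsilon^{w_k}$, for $k=1,\dots,d$. In the Laplace expansion along these rows, the term with column set $S$ is multiplied by $\varepsilon^{\sum_{\alpha\in S}\langle w,\alpha\rangle}$. The exponent is smallest only for $S=\Lambda_1$. Therefore,
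\begin{equation}\label{eqSplit}
\init(V_{\Lambda_1\cup\Lambda_2})=\pm V_{\Lambda_1}V_{\Lambda_2},
\end{equation}
where the two factors depend on disjoint sets of nodes.

Let $\mathcal C$ and $\pi$ define the rectangle. If $\Lambda\not\subseteq\mathcal C$, then some vertex of the convex hull of $\Lambda$ lies outside $\mathcal C$. A vertex is strictly separated from the other points by an integer linear form. By (\ref{eqSplit}), Lemma~\ref{lemLimit}, and (\ref{eqBasic}), deleting it does not increase $\kappa^*(V_\Lambda)$. Repeating this step, we may assume that $\Lambda\subseteq\mathcal C$.

Now divide $\Lambda$, according to the value of $\pi_1$, into consecutive parts $\Lambda_1,\dots,\Lambda_g$, each of which is mapped bijectively onto a translate of $R_m$. Applying (\ref{eqSplit}) $g-1$ times gives
$$\kappa^*(V_\Lambda)\geq\kappa^*(V_{\Lambda_1}\cdots V_{\Lambda_g}).$$
The factors depend on disjoint sets of nodes. By Lemma~\ref{lemGrid}, their product has an initial form $c\det X_1\cdots\det X_g$, in which all entries are linearly independent. Lemma~\ref{lemLimit} and Proposition~\ref{propDet} complete the proof.
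\end{proof}

\begin{theorem}\label{thMain}
Let $\Lambda$ contain an $a\times b$ rectangle, where $a\geq b\geq4$. Then every algorithm for any of the problems (I), (H), (U), over $\R$ or $\C$, has cost at least
$$\frac18\left\lfloor\frac ab\right\rfloor\left\lfloor\frac{b-1}3\right\rfloor^\omega-\frac14.$$
\end{theorem}

\begin{proof}
Put $g=\lfloor a/b\rfloor$ and $m=b-1$, and let $\beta\in\Lambda\cap\mathcal C$ be the point with $\pi(\beta)=(0,b-1)$. Intersecting $\mathcal C$ with the half-spaces $\pi_1\leq gb-1$ and $\pi_2\leq b-2$ shows that both $\Lambda$ and $\Lambda\setminus\{\beta\}$ contain a $g(m+1)\times m$ rectangle. For an algorithm of cost $L$, Propositions~\ref{propDetect}, \ref{propProgram}, and \ref{propRect} give $8L+2\geq g\lfloor m/3\rfloor^\omega$.
\end{proof}

\subsection{Degree bounds and convex supports}

We first apply Theorem~\ref{thMain} to the two standard polynomial spaces.

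\begin{theorem}\label{thDegree}
Fix $d\geq2$, and let $\mathcal P_\Lambda$ consist either of the polynomials of total degree at most $n$, or of those of degree at most $n$ in each variable. There is a constant $c_d>0$ such that, for all large $n$, each of the problems (I), (H), (U) has cost at least $c_dN^{\omega/2}$.
\end{theorem}

\begin{proof}
Let $k=h^2$ be the largest square not exceeding $n/d$, and assume that $h\geq2$. In both cases, $\Lambda$ includes the cube $\{0,\dots,k-1\}^d$, and $N\leq(n+1)^d=O(k^d)$. By Theorem~\ref{thMain}, it suffices to find a $b\times b$ rectangle with $b\geq\lfloor k^{d/2}/4\rfloor$.

Let $e=\lfloor d/2\rfloor$ and $K=k^e$. For $\alpha$ in the cube, let $u,v\in\{0,\dots,K-1\}$ be the numbers whose digits in base $k$ are the first $e$ and the last $e$ coordinates of $\alpha$. They are integer linear functions of $\alpha$. If $d$ is even, then $\pi=(u,v)$ and $\mathcal C=[0,k-1]^d$ define a $K\times K$ rectangle.

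If $d$ is odd, let $r\in\{0,\dots,h^2-1\}$ be the middle coordinate, and put
$$\pi=(hu-v,\ hv-r),\qquad b=\lfloor hK/4\rfloor=\lfloor k^{d/2}/4\rfloor.$$
Let $0\leq i,j<b$ be integers. The equation $\pi=(i,j)$ means that $v=hu-i$ and $r=h^2u-hi-j$. Exactly one integer $u$, namely $u=\lceil(hi+j)/h^2\rceil$, gives $0\leq r<h^2$. Since $K\geq h^2\geq4$, this solution satisfies
$$0\leq u<\frac{3K}8+1\leq K,\qquad 0\leq v=\frac{j+r}h<\frac K4+h\leq K.$$
So $(i,j)$ has exactly one preimage in the cube, and we can take $\mathcal C=[0,k-1]^d\cap\pi^{-1}([0,b-1]^2)$.
\end{proof}

In the plane, a bound can be given for every convex support. It depends on how far the support is from being one-dimensional.

\begin{theorem}\label{thPolygon}
Let $\Lambda\subset\Z_{\geq0}^2$ be the set of lattice points of a convex polygon, and let $\ell$ be the least number of parallel lines that cover $\Lambda$. If $\ell>200$, then each of the problems (I), (H), (U) has cost at least $cN\ell^{\omega-2}$, where $c>0$ is an absolute constant.
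\end{theorem}

\begin{proof}
By the theorem of \cite{John}, there is a Euclidean norm in which the polygon contains a disc of radius $1$ and lies in the concentric disc of radius $2$. Choose a reduced basis $v_1,v_2$ of $\Z^2$ for this norm, so that $|v_1|\leq|v_2|$ and the angle between the two vectors is between $60$ and $120$ degrees. The lattice lines parallel to $v_1$ are at least $\sqrt3\,|v_2|/2$ apart. Hence,
$$\ell\leq1+\frac5{|v_2|},\qquad N\leq\left(1+\frac5{|v_2|}\right)\left(1+\frac4{|v_1|}\right).$$
In particular, $|v_2|\leq1/40$. Let $o$ be a lattice point within distance $|v_2|$ of the center, and put $a=\lfloor1/(3|v_1|)\rfloor$ and $b=\lfloor1/(3|v_2|)\rfloor$. The points $o+iv_1+jv_2$, with $0\leq i<a$ and $0\leq j<b$, are all the lattice points of a parallelogram inside the smaller disc. Their coordinates $(i,j)$ show that $\Lambda$ contains an $a\times b$ rectangle. Finally, $a\geq b\geq13$, $\ell\leq17b$, and $N\leq221ab$. The bound in Theorem~\ref{thMain} is therefore at least a constant times $ab^{\omega-1}$, and thus at least a constant times $N\ell^{\omega-2}$.
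\end{proof}

\begin{remark}\label{remUpper}
Let $\Lambda$ be the set of lattice points of a convex polygon, with exponents bounded by a fixed power of $N$, and let $v$ be the primitive direction of $\ell$ parallel lines covering it. Order the columns of $M=M_\Lambda$ line by line. Except at the start of a line, each column is the previous one multiplied by $\operatorname{diag}(z_1^v,\dots,z_N^v)$. So $M$ is Vandermonde-like, with displacement rank at most $\ell$, and its generators can be computed with $O(N\ell\log N)$ operations. \cite{BJS} solve such systems with $N^{1+o(1)}\ell^{\omega-1}$ operations by a randomized algorithm, whose random choices can be fixed for generic inputs. Given $\omega>2$, this and Theorem~\ref{thPolygon} yield a dichotomy: along a sequence of such supports, (I) has cost $N^{1+o(1)}$ or less if and only if $\ell=N^{o(1)}$.
\end{remark}

Finally, we show that the exponent $\omega/2$ is exact for the nodes from which the lower bound originates.

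\vspace{3mm}

\textbf{Example \ref{exLines}} (revisited):
Let $m\geq3$, and let $W$ be the polynomial in the $s_{ij}$ obtained by restricting $V_{R_m}$ to nodes on the lines $t=\tau_j$. The computation leading to (\ref{eqEntries}) moves the nodes only along these lines and needs only that the $\tau_j$ are distinct. So $W$ has an initial form $c\det X$. As $\det X$ is irreducible, it divides $\init(p)$ for some irreducible factor $p$ of $W$, and $\kappa^*(p)\geq\lfloor m/3\rfloor^\omega$. The determinant of $M_{R_m}^{-1}$ is $1/W$, so some entry of this matrix, and hence some coefficient of the interpolant, has a pole along $p$. By Proposition~\ref{propProgram}, computing the interpolant has cost at least $(\lfloor m/3\rfloor^\omega-2)/8$. Together with the algorithm described earlier, this shows that the cost is exactly $N^{\omega/2+o(1)}$. \qed

\section{Conclusion}\label{secConclusion}

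We showed that interpolation at $N$ arbitrary nodes in two or more variables has cost at least of order $N^{\omega/2}$. With $\omega=9/4$, this is $N^{9/8}$, and the quasi-linear algorithms for one variable and for grids cannot be extended to general nodes. The obstruction lies in the nodes that are not unisolvent. Every algorithm has to detect the hypersurface that they form, even if it is only required to work for generic inputs, and near a suitable grid this hypersurface is described, to leading order, by a large unstructured determinant.

The exact exponent for unrestricted nodes is not determined here. For bivariate polynomials of a given degree, it lies between $\omega/2$ and $(\omega+1)/2$, that is, between $9/8$ and $13/8$. Our results concern exact algebraic computation in characteristic zero. They do not cover approximate algorithms, bit complexity over finite fields, or underdetermined problems with many more monomials than nodes.

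\end{document}
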